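\documentclass[reqno,a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[top=2.4cm,bottom=2.2cm,left=2.6cm,right=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{\textbf{The Lemmens-Seidel problem for several angles}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix $k$ angles. We show that, for large $r$, no system of lines in $\mathbb{R}^r$ with these angles is larger than the system spanned by the vectors of norm $2k+1$ in the lattice $\mathbb{Z}\oplus\sqrt2\,\mathbb{Z}^{r-1}$, and that no other system is as large. The main tool is a structure theorem, which turns all but $O(r^{k-1})$ of the lines into a family of finite sets.
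\end{abstract}

\section{Introduction}

Lemmens and Seidel \cite{LS} asked how many lines can pass through the origin of $\mathbb{R}^r$ if every two of them meet at a prescribed angle $\arccos\alpha$. Write $N_\alpha(r)$ for the answer. They proved that $N_{1/3}(r)=2r-2$ for $r\geqslant15$, and they conjectured a formula for $N_{1/5}(r)$. This formula was confirmed for large $r$ by Neumaier \cite{Neu} and in general by Cao, Koolen, Lin and Yu \cite{CKLY}.

For an arbitrary fixed angle there are two central theorems. Balla, Dr\"axler, Keevash and Sudakov \cite{BDKS} proved that $N_\alpha(r)\leqslant2r-2$ for large $r$, with equality only for $\alpha=1/3$. Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} then found $\lim N_\alpha(r)/r$ for every $\alpha$; see \cite{BB} for later progress.

Much less is known when several angles are allowed. For a set $A\subset[0,1)$ of size $k$, let $N_A(r)$ be the largest number of lines through the origin of $\mathbb{R}^r$ such that the cosine of the angle between any two of them lies in $A$. Delsarte, Goethals and Seidel \cite{DGS} proved that $N_A(r)=O(r^{2k})$. Bukh \cite{Bukh} conjectured that $N_A(r)=O(r^k)$ for fixed $A$. This was proved in \cite{BDKS}, with a leading constant that grows like $2^k(k-1)!$. For $k=2$, Ganzhinov and Sz\"oll\H{o}si \cite{GS} constructed $2(r-1)(r-2)$ lines with $A=\{1/5,3/5\}$, and Tricot \cite{Tri} studied this pair of angles in small dimensions.

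In this paper we find the exact analogue of the bound $2r-2$ for every $k$, together with the extremal system. The correct leading constant is $2^k/k!$. We also show that more than $O(r^{k-1})$ lines can exist only if certain ratios formed from $A$ are integers. For two angles it follows that $N_A(r)$ is either linear or quadratic in $r$, and we decide which for every pair.

Our results concern fixed angles, and the dimensions we need are large because we use Ramsey's theorem. We do not improve the known bounds for angles that vary with $r$. In particular, the asymptotic size of the largest equiangular system in $\mathbb{R}^r$ remains open.

\section{Outline of the paper}

Throughout, $A=\{\alpha_0,\ldots,\alpha_{k-1}\}$ with $0\leqslant\alpha_0<\cdots<\alpha_{k-1}<1$, and we put $\alpha_k:=1$. The norm of a vector means its squared length. Asymptotic notation refers to $r\to\infty$ with the angles fixed.

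Let $\mathcal{L}_k(r)$ be the system of lines spanned by the vectors
\[
(a,\sqrt2\,b),\qquad a\in\mathbb{Z}_{>0},\quad b\in\mathbb{Z}^{r-1},\quad a^2+2|b|^2=2k+1 .
\]
All inner products of these vectors are odd. Hence the cosines of the angles lie in
\[
A_k:=\Big\{\frac1{2k+1},\frac3{2k+1},\ldots,\frac{2k-1}{2k+1}\Big\}.
\]
The size $R_k(r)$ of $\mathcal{L}_k(r)$ equals $2^k\binom{r-1}{k}+O(r^{k-3})$. The first values are in Table \ref{tab}.

\begin{table}[ht]
\centering
\caption{The size of $\mathcal{L}_k(r)$}\label{tab}
\smallskip
\begin{tabular}{c|cccc}
$k$&1&2&3&4\\\hline
$R_k(r)$&$2r-2$&$2(r-1)(r-2)$&$8\binom{r-1}{3}$&$16\binom{r-1}{4}+2r-1$
\end{tabular}
\end{table}

The main theorem of the paper is the following.

\begin{theorem}\label{main}
For every set $A$ of size $k$ and all sufficiently large $r$ we have $N_A(r)\leqslant R_k(r)$. More precisely, the following hold.
\begin{enumerate}[(i)]
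\item If $A\neq A_k$, then $\limsup_{r\to\infty}N_A(r)/r^k<2^k/k!$.
\item If $A=A_k$ and $r$ is large, then $N_A(r)=R_k(r)$, and every system of this size is isometric to $\mathcal{L}_k(r)$.
\end{enumerate}
\end{theorem}

To describe the other sets of angles, define
\[
t_i:=\frac{1-\alpha_i}{\alpha_{i+1}-\alpha_i},\qquad l_i:=\frac{\alpha_i-\alpha_0}{\alpha_1-\alpha_0}\qquad(0\leqslant i<k).
\]
Let $m_A(v)$ be the largest size of a family of $t_0$-subsets of a $v$-set whose pairwise intersection sizes lie in $\{l_0,\ldots,l_{k-1}\}$. If $t_0$ is not an integer, put $m_A(v):=0$.

\begin{theorem}\label{sets}
For every set $A$ of size $k$ the following hold.
\begin{enumerate}[(i)]
\item $m_A(r-1)\leqslant N_A(r)\leqslant O\big(m_A(3r)+r^{k-1}\big)$.
\item $N_A(r)=O(r^{k-1})$, unless every $t_i$ is an integer with $t_i\geqslant k-i$.
\item $N_A(r)\leqslant\big(\prod_{i=0}^{k-1}(2/t_i)+o(1)\big)r^k$. If $\alpha_0=0$, this bound can be halved.
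\end{enumerate}
\end{theorem}

Part (ii) is in the spirit of the integrality theorems of Larman, Rogers and Seidel \cite{LRS} and Nozaki \cite{Noz}. For equally spaced cosines we obtain the asymptotic value, apart from finitely many exceptions in each family.

\begin{theorem}\label{generic}
Let $t\geqslant k\geqslant2$ be integers and let $A=\{\alpha+j(1-\alpha)/t\mid 0\leqslant j<k\}$. For all but finitely many $\alpha\in[0,1)$, and for all irrational ones,
\[
N_A(r)=(1+o(1))\binom rk\Big/\binom tk .
\]
\end{theorem}

\begin{corollary}\label{two}
Let $A=\{\alpha,\beta\}$ with $\alpha<\beta$, and put $t:=(1-\alpha)/(\beta-\alpha)$. If $t$ is not an integer, then $N_A(r)=\Theta(r)$. If $t$ is an integer, then $N_A(r)=\Theta(r^2)$. Moreover, for each integer $t$ and all but finitely many $\alpha$, we have $N_A(r)=(1+o(1))r^2/(t(t-1))$.
\end{corollary}

In Section \ref{sec:pre} we replace large cliques of vectors by new objects, called kernels. They play the role of the fat vertices of Hoffman \cite{Hof} (see also \cite{KKY}) and of the kernels of sunflowers in the work of Deza, Erd\H{o}s and Frankl \cite{DEF}. In Section \ref{sec:pillar} we bound the pillar over a kernel up to a constant factor. The name and the idea of a pillar come from \cite{LS}, and the combination of Ramsey's theorem with a rank inequality comes from \cite{Bukh,BDKS}. The main new step is in Section \ref{sec:atoms}. There we show that almost every point of a pillar is an exact sum of orthogonal atoms, taken from a list of about $2r$ atoms at most. Theorems \ref{sets} and \ref{generic} are derived in Section \ref{sec:const}, and Theorem \ref{main} in Section \ref{sec:ext}.

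\section{Preliminaries}\label{sec:pre}

\subsection{Matrices}

We write $\|P\|$ for the Frobenius norm of a real matrix $P$.

\begin{lemma}\label{rank}
Let $P$ be a real $n\times n$ matrix.
\begin{enumerate}[(i)]
\item $(\tr P)^2\leqslant\rk(P)\,\|P\|^2$.
\item If the diagonal entries are at least $\theta>0$, all entries have absolute value at most $\theta'$, and each row has at most $\Delta$ non-zero entries, then $n\leqslant(\theta'/\theta)^2\Delta\rk(P)$.
\item $\|\mathbf{I}-P\|^2\geqslant n-\rk(P)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number $|\tr P|$ is at most the sum of the singular values of $P$. So the Cauchy--Schwarz inequality gives (i), and (ii) follows from (i). For (iii), note that $\mathbf{I}-P$ is the identity on the null space of $P$.
\end{proof}

\subsection{Codes and kernels}

Let $L\subset[-1,1)$ be a finite set whose non-negative elements are $\alpha_0,\ldots,\alpha_{k-1}$. An \emph{$L$-code} is a set $X$ of unit vectors in $\mathbb{R}^r$, called \emph{points}, such that $x\cdot y\in L$ for distinct $x,y\in X$. We fix an $L$-code $X$ until the end of Section \ref{sec:atoms}. Implicit constants depend only on $L$, unless a subscript says otherwise.

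Let $g\leqslant1$ be the least distance between two elements of $L\cup\{0,1\}$. Put
\[
c:=\lceil16/g^2\rceil,\qquad q:=\lceil g^{-3}\rceil+2 .
\]
By Ramsey's theorem, choose $B\geqslant q$ such that every colouring of the pairs of a $B$-set by elements of $L$ has a monochromatic $q$-set. Note that $q$ vectors of norm at most $1$ cannot have all their pairwise inner products at most $-g$, since their sum would have negative norm.

Let $s_0>Bc$ be a large constant, to be chosen in Lemma \ref{round}, and put $s_j:=(c+1)^js_0$. For $0\leqslant j<k$, a \emph{kernel of level $j$} is a set of $s_j$ points with all pairwise inner products equal to $\alpha_j$. An \emph{object} is a point or a kernel. For a point $x$ put $v_x:=x$, and for a kernel $C$ let $v_C$ be its centroid.

\begin{lemma}\label{round}
Let $s_0$ be large enough in terms of $L$. For all objects $o,o'$, the number $v_o\cdot v_{o'}$ is within $4c/s_0<g/2$ of an element of $L\cup\{1\}$, which we denote by $\langle o,o'\rangle$. Moreover, the following hold.
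\begin{enumerate}[(i)]
\item For every object $o$ and kernel $C$, we have $\langle o,x\rangle=\langle o,C\rangle$ for all but at most $c$ points $x\in C$.
\item On any set of at most $B+3$ objects, the matrix $(\langle o,o'\rangle)$ is positive semidefinite.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C$ have level $j$. The Gram matrix of the vectors $x-v_C$, $x\in C$, is $(1-\alpha_j)(\mathbf{I}-\mathbf{J}/s_j)$, where $\mathbf{J}$ is the all-ones matrix. Hence
\[
\sum_{x\in C}(v_o\cdot x-v_o\cdot v_C)^2\leqslant1 .
\]
So $|v_o\cdot x-v_o\cdot v_C|<g/4$ for all but at most $c$ points $x\in C$.

Suppose that, for every point $x$, the number $v_o\cdot x$ is within $\zeta\leqslant g/8$ of $L\cup\{1\}$. Then all but at most $c$ points of $C$ give the same nearest element $\tau$, and $|v_o\cdot v_C-\tau|\leqslant\zeta+2c/s_0$. We apply this first to a point $o$, with $\zeta=0$. The result allows us to apply it to a kernel $o$, with $\zeta=2c/s_0$. This proves the first assertion and (i).

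The matrix in (ii) is entrywise within $4c/s_0$ of a Gram matrix. There are only finitely many matrices of order at most $B+3$ with entries in $L\cup\{1\}$. Hence (ii) holds for large $s_0$.
\end{proof}

In the situation of (i), we call $x$ \emph{typical} for $o$ if $\langle o,x\rangle=\langle o,C\rangle$. As $s_0>Bc$, every kernel has a point that is typical for any $B$ given objects. By (ii), we may compute with up to $B+3$ objects as if they were vectors.

A kernel $K$ of level $j$ satisfies $\langle K,K\rangle=\langle x,K\rangle=\alpha_j$ for $x\in K$. Two kernels $K,K'$ of level $j$ satisfy $\langle K,K'\rangle\leqslant\alpha_j$. If equality holds, then by (ii) they have the same product with every object, and from now on we regard them as the same kernel. A subset of $X$ \emph{contains} a kernel if it contains one of the point sets that represent it.

\section{Pillars}\label{sec:pillar}

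In this section we obtain bounds with the right power of $r$. The \emph{pillar} over a kernel $K$ of level $j$ is
\[
P(K):=\{x\in X\mid\langle x,K\rangle=\alpha_j\}.
\]

\begin{lemma}\label{above}
Let $K$ have level $j$, and let $C$ be a kernel contained in $P(K)$. Then $\langle C,K\rangle=\alpha_j$, and either $C=K$ or $C$ has level greater than $j$.
\end{lemma}
\begin{proof}
A point of $C$ that is typical for $K$ shows that $\langle C,K\rangle=\alpha_j$. Hence $0\leqslant\langle C-K,C-K\rangle=\langle C,C\rangle-\alpha_j$, with equality only if $C=K$.
\end{proof}

\begin{proposition}\label{crude}
If $Z\subseteq X$ contains kernels of at most $m$ different levels, then $|Z|=O(r^m)$.
\end{proposition}
\begin{proof}
We use induction on $m$. The case $m=0$ is Ramsey's theorem. Let $m\geqslant1$, and let $j$ be the least level of a kernel contained in $Z$.

\begin{claim}\label{c1}
If $K$ has level $j$, then $|Z\cap P(K)|=O(r^m)$.
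\end{claim}
\noindent{\bf Proof of Claim \ref{c1}:} For $x\in Z\cap P(K)$, consider the points $y\in Z\cap P(K)$ with $x\cdot y\neq\alpha_j$. By Lemma \ref{above}, a kernel of level $j$ among them would equal $K$. It would then have a typical point $y$ with $x\cdot y=\alpha_j$, which is absurd. So there are $O(r^{m-1})$ such points $y$, by induction. The matrix $(x\cdot y-\alpha_j)$ on $Z\cap P(K)$ has rank at most $r+1$, and Lemma \ref{rank} (ii) gives the claim.\qed

\begin{claim}\label{c2}
The set $Z$ contains $O(1)$ kernels of level $j$.
\end{claim}
\noindent{\bf Proof of Claim \ref{c2}:} Otherwise Ramsey's theorem gives $\max\{q,s_j\}$ such kernels $K_1,K_2,\ldots$ with a common pairwise product $\gamma<\alpha_j$. By the choice of $q$, the number $\gamma$ is not negative. So $\gamma=\alpha_i$ with $i<j$.

For $a=1,\ldots,s_i$ in turn, choose $x_a\in K_a$ typical for $x_1,\ldots,x_{a-1}$ and for $K_{a+1},\ldots,K_{s_i}$. This is possible, as $cs_i<s_j$. The chosen points form a kernel of level $i$ in $Z$, contrary to the choice of $j$.\qed

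\medskip
Remove from $Z$ the pillars over its kernels of level $j$. By the two claims, this removes $O(r^m)$ points. The remainder contains no kernel of level $j$, so it has $O(r^{m-1})$ points.
\end{proof}

In particular $|X|=O(r^k)$, as was shown in \cite{BDKS}.

\begin{corollary}\label{atypical}
Let $K$ be a kernel of level $j$ and let $o$ be an object. Then $\langle x,o\rangle=\langle K,o\rangle$ for all but $O(r^{k-j-1})$ points $x\in P(K)$.
\end{corollary}
\begin{proof}
By Lemmas \ref{above} and \ref{round} (i), the set of exceptional points contains only kernels of level greater than $j$. Now apply Proposition \ref{crude}.
\end{proof}

\section{Atoms}\label{sec:atoms}

Fix a kernel $K$ of level $j$, and put
\[
Y:=P(K),\qquad h:=k-j,\qquad t:=t_j .
\]
In this section we describe all but $O(r^{h-1})$ points of $Y$ exactly. We only use points of $Y$ and kernels contained in $Y$. For two such objects define
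\[
(o,o'):=\frac{\langle o,o'\rangle-\alpha_j}{\alpha_{j+1}-\alpha_j}=\frac{\langle o-K,o'-K\rangle}{\alpha_{j+1}-\alpha_j},
\]
and extend this bilinearly to formal combinations. The form is positive semidefinite on any $B+2$ objects. It takes no value in the open interval $(0,1)$ on pairs of objects, and its non-zero values have absolute value at least $g$. We have $(K,o)=0$ for all $o$, and $(x,x)=t\leqslant1/g$ for $x\in Y$. The matrix $((x,y))_{x,y\in Y}$ has rank at most $r+1$.

If $h\geqslant2$, an \emph{atom} is a kernel of level $j+1$ contained in $Y$. If $h=1$, an atom is a point of $Y$. In both cases,
\[
(e,e)=1\quad\text{and}\quad(e,f)\leqslant0\qquad\text{for distinct atoms $e,f$.}
\]
Put $Y_e:=\{x\in Y\mid(x,e)=1\}$. For a set $\cQ$ of atoms, let $\Gamma[\cQ]$ be the set of atoms that have non-zero product with some member of $\cQ$. Thus $\cQ\subseteq\Gamma[\cQ]$. Two distinct atoms with non-zero product are called \emph{neighbours}.

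\subsection{The Gram matrix of the atoms}

\begin{lemma}\label{degree}
Every point or atom $o$ has non-zero product with fewer than $B$ atoms.
\end{lemma}
\begin{proof}
Otherwise $q$ of these atoms have a common pairwise product. It cannot be negative, so the $q$ atoms are orthonormal. Bessel's inequality then gives $qg^2\leqslant(o,o)\leqslant1/g$, a contradiction.
\end{proof}

For a set $\cE$ of atoms, let $E:=((e,f))_{e,f\in\cE}$ be its Gram matrix. Atoms $e,f$ are \emph{opposite} if $(e,f)=-1$, that is, if $f=-e$. Let $u(\cE)$ be the number of atoms in $\cE$ that have no opposite in $\cE$.

\begin{lemma}\label{frob}
There is a constant $0<\eta\leqslant1/2$, depending only on $L$, such that $\|E\|^2\leqslant2|\cE|-2\eta\,u(\cE)$.
\end{lemma}
\begin{proof}
All atoms in this proof belong to $\cE$. Put $\nu(e):=\sum_{f\neq e}(e,f)^2$ and $w_e:=e-\sum_{f\neq e}(e,f)f$. Then
\[
0\leqslant(w_e,w_e)=1-\nu(e)+\sum_{f\neq f'}(e,f)(e,f')(f,f'),
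\]
where $f,f'$ run over the neighbours of $e$. Every term of the last sum is at most $0$. So $\nu(e)\leqslant1$. If equality holds, then $w_e$ has norm $0$ and the neighbours of $e$ are pairwise orthogonal.

Suppose that $e,f$ are neighbours with $\nu(e)=\nu(f)=1$. If $f$ had a neighbour $f'\neq e$, then $(e,f')=0$, and hence
\[
0=(w_e,f')\leqslant-(e,f)(f,f')<0 .
\]
So $e$ is the only neighbour of $f$, and $\nu(f)=1$ shows that $e$ and $f$ are opposite.

Therefore an atom without an opposite either has $\nu<1$ or has a neighbour with $\nu<1$. By Lemma \ref{degree}, at least $u(\cE)/B$ atoms have $\nu<1$, and $\nu$ takes its values in a finite set that depends only on $L$. As $\|E\|^2=|\cE|+\sum_e\nu(e)$, the lemma follows.
\end{proof}

\subsection{Subtracting atoms}

Let $h\geqslant2$ and let $\cQ$ be a set of atoms. For $x,y\in Y$ define
\[
\tilde x:=x-\sum_{e\in\Gamma[\cQ],\ x\in Y_e}e,\qquad H(x,y):=(\tilde x,y).
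\]
We call $x$ \emph{clean} if $(\tilde x,f)=0$ for all $f\in\cQ$.

\begin{lemma}\label{subtract}
With this notation, the following hold.
\begin{enumerate}[(i)]
\item The entries of $H$ are $O(1)$, and $\rk(H)\leqslant r+1+B|\cQ|$.
\item Only $O(|\cQ|r^{h-2})$ points are not clean.
\item If $x$ is clean, then $\{y\mid H(x,y)\neq0\}$ is covered by $O(1)$ sets $Y_f$ with $f\notin\cQ$, together with $O(r^{h-2})$ further points.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from Lemma \ref{degree}.

(ii) Fix $f\in\cQ$. Since $\Gamma[f]\subseteq\Gamma[\cQ]$, we have
\[
(\tilde x,f)=(x,f)-\sum_{e\in\Gamma[f],\ (x,e)=1}(e,f).
\]
Suppose that the set $\{x\mid(\tilde x,f)\neq0\}$ contains a kernel $C$ of level $j$ or $j+1$. Take $x\in C$ typical for all atoms in $\Gamma[f]$. If $C=K$, every term above vanishes. If $C$ is an atom, then $(x,f)=(C,f)$, and for $e\in\Gamma[f]$ we have $(x,e)=1$ exactly when $e=C$. So the sum also equals $(C,f)$. In both cases $(\tilde x,f)=0$, a contradiction. By Proposition \ref{crude}, the set has $O(r^{h-2})$ points.

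(iii) There are $O(1)$ atoms $f$ with $(\tilde x,f)\neq0$, and none of them lies in $\cQ$. Remove their sets $Y_f$ from $\{y\mid H(x,y)\neq0\}$. Suppose that the remainder contains a kernel $C$ of level $j$ or $j+1$. Then $(\tilde x,C)=0$, because either $C=K$, or $C$ is an atom whose set $Y_C$ was not removed. A point $y\in C$ that is typical for all objects occurring in $\tilde x$ then has $H(x,y)=0$, a contradiction. Now apply Proposition \ref{crude}.
\end{proof}

Atoms are not vectors of $\mathbb{R}^r$, so their Gram matrix need not have small rank. The next lemma shows that it is close to a matrix of small rank, provided that each atom lies under enough points.

\begin{lemma}\label{approx}
Let $h\geqslant2$ and $\eps>0$. There is a constant $\Lambda$ such that the following holds for large $r$. If $\cE$ is a set of at most $3r$ atoms with $|Y_e|\geqslant\Lambda r^{h-2}$ for all $e\in\cE$, then there is a matrix $E'$ with
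\[
\rk(E')\leqslant(1+\eps)r,\qquad\|E-E'\|^2\leqslant\eps r .
\]
\end{lemma}
\begin{proof}
In this proof, $\Lambda\geqslant1$ and the implicit constants do not depend on $\Lambda$. Let $\mu_e$ be the uniform probability measure on $Y_e$, and put $\mu:=\sum_{e\in\cE}\mu_e$. By Lemma \ref{degree}, each point has $\mu$-measure at most $B/(\Lambda r^{h-2})$. Since $Y_e\subseteq P(e)$, Corollary \ref{atypical} gives
\begin{equation}\label{typ}
\mu_e\{x\mid(x,o)\neq(e,o)\}=O(1/\Lambda)\qquad\text{for every $e\in\cE$ and every object $o$.}
\end{equation}

Let $\cQ$ be the set of all atoms $f$ with $\mu(Y_f)\geqslant\sqrt\Lambda$. Since $\sum_f\mu(Y_f)\leqslant3Br$, we have $|\cQ|=O(r/\sqrt\Lambda)$. We apply Lemma \ref{subtract} to $\cQ$. The set $Z$ of points that are not clean satisfies $\mu(Z)=O(r/\Lambda^{3/2})$. Hence
\[
\cE_0:=\{e\in\cE\setminus\Gamma[\cQ]\mid\mu_e(Z)\leqslant1/\Lambda\}
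\]
contains all but $O(r/\sqrt\Lambda)$ atoms of $\cE$. For $e\in\cE_0$ and $e'\in\cE$ define
\[
E'(e,e'):=\int_{Y\setminus Z}\int_YH(x,y)\,d\mu_{e'}(y)\,d\mu_e(x),
\]
and let the other rows of $E'$ be zero. Then $\rk(E')\leqslant\rk(H)\leqslant r+1+O(r/\sqrt\Lambda)$.

Let $e\in\cE_0$. By \eqref{typ}, the inner integral equals $(\tilde x,e')+O(1/\Lambda)$. Again by \eqref{typ}, all $x$ outside a set of $\mu_e$-measure $O(1/\Lambda)$ satisfy $(x,f)=(e,f)$ for every $f\in\Gamma[e']$. For such an $x$, the only atom $f\in\Gamma[e']$ that can satisfy $x\in Y_f$ is $e$. As $e\notin\Gamma[\cQ]$, it follows that $(\tilde x,e')=(e,e')$. Therefore
\[
E'(e,e')=E(e,e')+O(1/\Lambda).
\]
On the other hand, Lemma \ref{subtract} (iii) and the definition of $\cQ$ give $\mu\{y\mid H(x,y)\neq0\}=O(\sqrt\Lambda)$ for every clean $x$. Hence
\[
\sum_{e'\in\cE}|E'(e,e')-E(e,e')|=O(\sqrt\Lambda).
\]
By the last two estimates, each row in $\cE_0$ contributes $O(1/\sqrt\Lambda)$ to $\|E-E'\|^2$. Each other row contributes $O(1)$. Thus $\|E-E'\|^2=O(r/\sqrt\Lambda)$, and it suffices to take $\Lambda$ large.
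\end{proof}

\subsection{The structure of a pillar}

We call a point $x$ \emph{regular} with respect to $\cE$ if there is a set $S_x\subseteq\cE$ of $t$ pairwise orthogonal atoms such that $x-\sum_{e\in S_x}e$ has norm $0$. Regular points can exist only if $t$ is an integer. Two regular points satisfy
\begin{equation}\label{sum}
(x,y)=\sum_{e\in S_x}\sum_{f\in S_y}(e,f).
\end{equation}
In particular, distinct regular points have distinct sets $S_x$.

\begin{theorem}\label{structure}
Let $0<\eps<1$ and let $r$ be large in terms of $L$ and $\eps$. There is a set $\cE$ of atoms with the following properties.
\begin{enumerate}[(i)]
\item $|\cE|+\eta\,u(\cE)\leqslant(2+\eps)r$.
\item There is a matrix $E'$ with $\rk(E')\leqslant(1+\eps)r$ and $\|E-E'\|^2\leqslant\eps r$.
\item All but $O_\eps(r^{h-1})$ points of $Y$ are regular with respect to $\cE$.
\end{enumerate}
\end{theorem}
\begin{proof}
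If $M:=|\cE|>0$, then Lemma \ref{frob} gives
\begin{equation}\label{ratio}
\frac{(\tr E)^2}{\|E\|^2}\geqslant\frac{M^2}{2M-2\eta\,u(\cE)}\geqslant\frac{M+\eta\,u(\cE)}2 .
\end{equation}
If $h=1$, take $\cE:=Y$ and $E':=E$. Then $t=1$ and $\rk(E)\leqslant r+1$, so the theorem follows from \eqref{ratio} and Lemma \ref{rank} (i).

Let $h\geqslant2$. Choose $\eps'\leqslant\eps$ small, and let $\Lambda$ be given by Lemma \ref{approx} for $\eps'$. Call an atom $e$ \emph{large} if $|Y_e|\geqslant\Lambda r^{h-2}$. Consider any set $\cE$ of $M$ large atoms, with $r\leqslant M\leqslant3r$. Passing from $E$ to $E'$ changes the trace and the Frobenius norm by factors $1+O(\sqrt{\eps'})$. So \eqref{ratio} and Lemma \ref{rank} (i) give
\[
M+\eta\,u(\cE)\leqslant(2+O(\sqrt{\eps'}))r\leqslant(2+\eps)r .
\]
In particular $M\neq3r$, so there are fewer than $3r$ large atoms. From now on, let $\cE$ be the set of all large atoms. Then (ii) holds. So does (i), which is trivial when $M<r$.

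To prove (iii), apply Lemma \ref{subtract} with $\cQ=\cE$. Discard the points that are not clean, and those that lie in some $Y_f$ with $f\in\Gamma[\cE]\setminus\cE$. This removes $O_\eps(r^{h-1})$ points. For a remaining point $x$, put $S_x:=\{e\in\cE\mid x\in Y_e\}$, so that $\tilde x=x-\sum_{e\in S_x}e$. For $e\in S_x$ we have
\[
0=(\tilde x,e)=-\sum_{f\in S_x\setminus\{e\}}(f,e).
\]
No term of this sum is positive, so the atoms of $S_x$ are pairwise orthogonal. Consequently
\[
H(x,x)=t-|S_x|=(\tilde x,\tilde x)\geqslant0,
\]
and $x$ is regular if $H(x,x)=0$.

Consider the principal submatrix of $H$ on the remaining points with $H(x,x)>0$. Its diagonal entries are at least $t-\lceil t\rceil+1>0$, and its rank is $O(r)$. By Lemma \ref{subtract} (iii), each of its rows has $O_\eps(r^{h-2})$ non-zero entries, since atoms outside $\cE$ are not large. By Lemma \ref{rank} (ii), its order is $O_\eps(r^{h-1})$.
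\end{proof}

\section{The leading constant}\label{sec:const}

In this section we prove Theorems \ref{sets} and \ref{generic}. We start with a bound for pillars.

\begin{proposition}\label{pillarbound}
The pillar over a kernel of level $j$ has at most $\big(\prod_{i=j}^{k-1}(2/t_i)+o(1)\big)r^{k-j}$ points. It has $O(r^{k-j-1})$ points, unless $t_i$ is an integer with $t_i\geqslant k-i$ for all $i\geqslant j$.
\end{proposition}
\begin{proof}
We use downward induction on $j$, with the notation of Section \ref{sec:atoms}. For $j=k-1$ we have $t_j=1$, and the statement is Theorem \ref{structure} (i) with $\cE=Y$.

Let $j<k-1$, and let $n$ be the number of regular points. Then $|Y|=n+O_\eps(r^{h-1})$. If $t$ is not an integer, then $n=0$. If $t$ is an integer with $t<h$, then $n\leqslant(3r)^t=O(r^{h-1})$. In every case, counting the pairs $(x,e)$ with $e\in S_x$ gives
\[
tn\leqslant\sum_{e\in\cE}|Y_e|\leqslant(2+\eps)r\,\max_{e\in\cE}|P(e)| .
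\]
The atoms have level $j+1$ and $\eps$ is arbitrary, so both assertions follow by induction.
\end{proof}

We now return to lines. Put $L:=A\cup(-A)$.

\begin{lemma}\label{signs}
A system of lines with cosines in $A$ either has $O(r^{k-1})$ lines, or is spanned by an $L$-code $X$, with one point on each line, such that $|X\setminus P(K)|=O(r^{k-1})$ for some kernel $K$ of level $0$.
\end{lemma}
\begin{proof}
Choose a unit vector on each line. By Proposition \ref{crude}, we may assume that there is a kernel $K$ of level $0$. If $\alpha_0=0$, then $P(K)=X$ by Lemma \ref{round} (ii).

Let $\alpha_0>0$, and replace $x$ by $-x$ whenever $\langle x,K\rangle=-\alpha_0$. Any kernel $C$ of level $0$ satisfies $|\langle C,K\rangle|\leqslant\alpha_0$, so $\langle C,K\rangle=\pm\alpha_0$. The minus sign is excluded by a typical point of $C$. Hence $C=K$, and $X\setminus P(K)$ contains no kernel of level $0$. Now apply Proposition \ref{crude}.
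\end{proof}

From now on, the notation of Section \ref{sec:atoms} refers to this kernel $K$. Thus $j=0$ and $h=k$.

\begin{proof}[Proof of Theorem \ref{sets}]
Parts (ii) and (iii) follow from Lemma \ref{signs} and Proposition \ref{pillarbound}. If $\alpha_0=0$, we apply the proposition to the $(L\cup\{-1\})$-code $X\cup(-X)$ instead, which gains a factor $2$.

For the lower bound in (i), send a $t_0$-subset of an $(r-1)$-set, with characteristic vector $b$, to the unit vector $(\sqrt{\alpha_0},\sqrt{\alpha_1-\alpha_0}\,b)$. Two sets that meet in $l_i$ elements give the inner product $\alpha_i$.

For the upper bound, apply Theorem \ref{structure} with $\eps=1/2$. Select each atom of $\cE$ independently with probability $1/2$. Keep a regular point $x$ if all atoms of $S_x$ are selected and none of their neighbours is. This happens with probability at least $2^{-tB}$, so some outcome keeps at least this proportion of the regular points. By \eqref{sum}, two distinct kept points satisfy $(x,y)=|S_x\cap S_y|$. This number is non-negative, so it lies in $\{l_0,\ldots,l_{k-1}\}$. Hence at most $m_A(3r)$ points are kept.
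\end{proof}

We use the following theorem of R\"odl \cite{Rodl}: for fixed $t\geqslant k$, a $v$-set has $(1-o(1))\binom vk/\binom tk$ subsets of size $t$, any two of which share fewer than $k$ elements.

\begin{proof}[Proof of Theorem \ref{generic}]
Here $t_0=t$ and $l_i=i$, so the lower bound follows from Theorem \ref{sets} (i) and R\"odl's theorem.

Put $\xi:=2\alpha t/(1-\alpha)$. We exclude the finitely many $\alpha$ for which $\xi$ is a fraction with numerator in $\{0,\ldots,2t\}$ and denominator in $\{1,\ldots,t^2\}$. These $\alpha$ are rational. The products of distinct points, and of distinct atoms, lie in
\[
\{0,1,\ldots,k-1\}\cup\{-\xi,-\xi-1,\ldots,-\xi-(k-1)\}.
\]
As $\xi>0$, two neighbouring atoms have product $-\xi$.

Let $x\neq y$ be regular. Put $i:=|S_x\cap S_y|$, and let $m$ be the number of pairs of neighbours in $S_x\times S_y$. By \eqref{sum} we have $(x,y)=i-m\xi$. By our assumption on $\xi$, it follows that
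\begin{equation}\label{cases}
m=0\ \text{ and }\ i<k,\qquad\text{or}\qquad m=1\ \text{ and }\ i=0 .
\end{equation}

Let $T$ be the set of ordered $k$-tuples of distinct atoms that lie in some $S_x$. By \eqref{cases}, each tuple comes from only one point. So $|T|=k!\binom tk n$, where $n$ is the number of regular points. Two different tuples $(e_1,\ldots,e_k)$ and $(f_1,\ldots,f_k)$ in $T$ satisfy $\prod_a(e_a,f_a)=0$. If they come from the same point, this holds because $S_x$ is orthonormal. Otherwise it follows from \eqref{cases} and $k\geqslant2$.

Thus the principal submatrix of the Kronecker power $E^{\otimes k}$ on $T$ is an identity matrix. With $E'$ as in Theorem \ref{structure}, both $\|E\|^2$ and $\|E'\|^2$ are $O(r)$. Hence $\|E^{\otimes k}-(E')^{\otimes k}\|^2=O(\eps r^k)$. By Lemma \ref{rank} (iii),
\[
|T|\leqslant\rk(E')^k+O(\eps r^k)\leqslant(1+O(\eps))r^k .
\]
As $\eps$ is arbitrary, this gives the upper bound.
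\end{proof}

Corollary \ref{two} follows from Theorems \ref{sets} and \ref{generic} and R\"odl's theorem, since $N_A(r)\geqslant r$ for every $A$.

\section{The extremal system}\label{sec:ext}

In this section we prove Theorem \ref{main}. Let $\Sigma_D$ be the set of vectors in $\{0,\pm1\}^D$ with exactly $k$ non-zero entries. We first show that a system of nearly maximum size contains almost all of $\mathcal{L}_k(D+1)$, for some $D$ close to $r$.

\begin{proposition}\label{stab}
Let $\eps>0$ be small in terms of $A$, and let $r$ be large in terms of $A$ and $\eps$. Suppose that a system with cosines in $A$ has at least $(2^k/k!-\eps)r^k$ lines. Then $A=A_k$. Moreover, there are an integer $D=(1+O(\eps))r$, a set $F\subseteq\Sigma_D$ with $|F|\geqslant(1-O(\eps))|\Sigma_D|$, and vectors $x_b$, $b\in F$, on lines of the system, such that
\[
x_b\cdot x_{b'}=1+2\,b\cdot b'\qquad\text{for all }b,b'\in F .
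\]
\end{proposition}
\begin{proof}
By Theorem \ref{sets} (ii) and (iii), we have $\alpha_0>0$ and $t_i=k-i$ for all $i$. Hence $\alpha_i=\alpha_0+i\delta$ with $\delta:=(1-\alpha_0)/k$.

Apply Lemma \ref{signs} and Theorem \ref{structure}. The regular points give distinct $k$-subsets of $\cE$, so $|\cE|\geqslant(2-O(\eps))r$. By Theorem \ref{structure} (i), it follows that $u(\cE)=O(\eps r)$. So, apart from $O(\eps r)$ atoms, $\cE$ consists of $D=(1+O(\eps))r$ opposite pairs $\pm e_1,\ldots,\pm e_D$. An atom other than $\pm e_i$ has non-positive product with both $e_i$ and $-e_i$. Hence $e_1,\ldots,e_D$ are orthonormal.

Only $O(\eps r^k)$ regular points involve an unpaired atom. Each other regular point equals $\sum_ib_ie_i$ for some $b\in\Sigma_D$. Let $F$ be the set of vectors $b$ that occur. Then $|F|\geqslant(1-O(\eps))|\Sigma_D|$, and the points belonging to $b,b'\in F$ have inner product $\alpha_0+\delta\,b\cdot b'$.

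Each of the relations $b\cdot b'=-1$ and $b\cdot b'=-k$ defines a regular graph of positive valency on $\Sigma_D$. As $F$ contains more than half of the vertices, both relations occur in $F$. So $\alpha_0-\delta$ and $\alpha_0-k\delta$ lie in $L$. The first number is less than $\alpha_0$, hence at most $-\alpha_0$, and this gives $\delta\geqslant2\alpha_0$. The second is at least $-\alpha_0-(k-1)\delta$, and this gives $\delta\leqslant2\alpha_0$. Thus $\delta=2\alpha_0$, which means that $A=A_k$. Multiplying the points by $\sqrt{2k+1}$ gives the vectors $x_b$.
\end{proof}

This proves Theorem \ref{main} (i). Since $\mathcal{L}_k(r)$ has $R_k(r)=(2^k/k!+o(1))r^k$ lines, the following theorem completes the proof of Theorem \ref{main}.

\begin{theorem}
Let $r$ be large in terms of $k$. Every system of at least $R_k(r)$ lines in $\mathbb{R}^r$ with cosines in $A_k$ is isometric to $\mathcal{L}_k(r)$.
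\end{theorem}
\begin{proof}
Fix a small $\eps>0$, and apply Proposition \ref{stab}. Choose a vector of norm $2k+1$ on each line, including the vectors $x_b$, and let $V$ be the set of chosen vectors. All inner products in $V$ are odd integers.

The assignment $(1,\sqrt2\,b)\mapsto x_b$, $b\in F$, preserves inner products. So it extends to a linear isometry $\phi$ from a subspace $U\subseteq\mathbb{R}^{1+D}$ into $\mathbb{R}^r$. Call a coordinate $i$ \emph{good} if $F$ contains at least three quarters of the vectors $b\in\Sigma_D$ with $b_i\neq0$. By averaging, all but $O(\eps D)$ coordinates are good.

If $i$ is good, then two members of $F$ differ only in the sign of their $i$-th entry. So $U$ contains the $i$-th coordinate vector; let $f_i$ be its image under $\phi$. Some member of $F$ is supported on good coordinates, so $U$ also contains $(1,0,\ldots,0)$; let $f_0$ be its image. These vectors are orthonormal. For $y\in V$ write
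\[
y=a(y)f_0+\sqrt2\sum_{i\text{ good}}\beta_i(y)f_i+\sqrt2\,w(y),
\]
where $w(y)$ is orthogonal to $f_0$ and to all the $f_i$.

\begin{claim}\label{integral}
For every $y\in V$, all $\beta_i(y)$ are integers and $a(y)$ is an odd integer.
\end{claim}
\noindent{\bf Proof of Claim \ref{integral}:} The number $y\cdot(x_b-x_{b'})$ is even for all $b,b'\in F$. A pair that differs only in the sign at $i$ shows that $2\beta_i(y)\in\mathbb{Z}$. As $y$ has norm $2k+1$, at most $4k+2$ of the numbers $\beta_i(y)$ are non-zero.

Fix a good coordinate $i$. Choose $b\in\Sigma_D$ with $b_i\neq0$ at random, and then a random coordinate $i'$ with $b_{i'}=0$. Let $b'$ be obtained from $b$ by exchanging the entries at $i$ and $i'$. Then $b'$ is uniformly distributed on the vectors of $\Sigma_D$ whose $i$-th entry is zero. So $b$ and $b'$ both lie in $F$ with probability at least $3/4-O(\eps)\geqslant1/2$. As $i'$ is uniformly distributed on the other coordinates, at least $(D-1)/2$ values of $i'$ admit such a pair in $F$. One of these values is good and satisfies $\beta_{i'}(y)=0$. For this pair, $y\cdot(x_b-x_{b'})=\pm2\beta_i(y)$. Hence $\beta_i(y)\in\mathbb{Z}$.

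Finally, let $b\in F$ be supported on good coordinates. Then $a(y)=y\cdot x_b-2\sum_ib_i\beta_i(y)$ is odd.\qed

\medskip
By Claim \ref{integral}, $w(y)\cdot w(y')$ is an integer for all $y,y'\in V$. So the vectors $w(y)$ generate an integral lattice. The vectors of norm $1$ in this lattice generate an orthogonal direct summand with an orthonormal basis, and we add this basis to the list of the $f_i$.

After changing signs in $V$, we have now shown the following. There are an integer $n$ and an integral lattice $W$ without vectors of norm $1$ such that
\[
V\subseteq\{(a,\sqrt2\,b,\sqrt2\,w)\mid a\in\mathbb{Z}_{>0},\ b\in\mathbb{Z}^n,\ w\in W,\ a^2+2|b|^2+2|w|^2=2k+1\}.
\]
Here $\Delta:=r-1-n$ satisfies $0\leqslant\Delta=O(\eps r)$, and $W$ has rank at most $\Delta$.

At most $R_k(n+1)$ members of $V$ have $w=0$. Let $2\leqslant i\leqslant k$. The vectors of norm $i$ in $W$, scaled to unit length, form a code whose inner products lie in $\{-1,-1+1/i,\ldots,1-1/i\}$. This set has $i$ non-negative elements, so there are $O(\Delta^i)$ such vectors by Proposition \ref{crude}. For each of them there are $O(r^{k-i})$ choices of $(a,b)$, as $|b|^2\leqslant k-i$. Therefore
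\[
|V|\leqslant R_k(n+1)+O\Big(\sum_{i=2}^k\Delta^ir^{k-i}\Big)\leqslant R_k(n+1)+O(\eps\Delta r^{k-1}).
\]
On the other hand, counting the vectors of $\Sigma_{r-1}$ that have exactly one non-zero entry among the last $\Delta$ coordinates gives
\[
R_k(r)\geqslant R_k(n+1)+2^k\Delta\binom n{k-1}.
\]
We have $n\geqslant r/2$, and the implicit constants do not depend on $\eps$. So, for small $\eps$, the assumption $|V|\geqslant R_k(r)$ forces $\Delta=0$. Then $W=0$, and our system is contained in a copy of $\mathcal{L}_k(r)$. As it has at least $R_k(r)$ lines, it equals this copy.
\end{proof}

\end{document}
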